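\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Non-integral growth of generating numbers]{Torsion-free
  pro-$p$ groups with non-integral growth of generating numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For every prime $p$ we construct a torsion-free $2$-generator
  pro-$p$ group $G$ such that each non-negative real number is the
  rank gradient of a finitely presented $\F_p[[G]]$-module.  This
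  disproves the mod-$p$ Atiyah conjecture for pro-$p$ groups.  It
  follows that, in a tower of open subgroups with torsion-free
  quotient group, generating numbers can grow with irrational slope,
  in contrast to the index formulae of Schreier and Iwasawa.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$.  Let $G$ be a pro-$p$ group and let $M$ be a finitely
generated module for the completed group algebra $\F_p[[G]]$.  For an
open normal subgroup $U$ of $G$, the minimal number of generators of
$M$ over $\F_p[[U]]$ is the dimension of the space of coinvariants
$M_U$.  The growth of these numbers is measured by the \emph{rank
  gradient}
$$
\beta_G(M) := \inf_U \frac{\dim M_U}{\lvert G:U \rvert}.
$$
The \emph{Atiyah conjecture for pro-$p$ groups} (see
\cite{Ja19,JaSh19}) predicts that every torsion-free pro-$p$ group $G$
satisfies
\begin{equation}\tag{$*$}\label{equ:star}
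  \beta_G(M) \in \Z \quad
  \text{for all finitely presented $\F_p[[G]]$-modules $M$.}
\end{equation}
We show that this is false for every $p$, and that torsion-freeness
does not restrict the values of $\beta_G$ at all.

\begin{thm}\label{thm:main}
  There is a torsion-free $2$-generator pro-$p$ group $G$ with the
  following property.  For every real number $\alpha \in [0,1]$ there
  exists $a \in \F_p[[G]]$ such that
  $$
  \beta_G \bigl( \F_p[[G]] / \F_p[[G]] a \bigr) = \alpha.
  $$
\end{thm}

Forming direct sums with free modules, one obtains every non-negative
real number.

Property \eqref{equ:star} holds for torsion-free $p$-adic analytic
pro-$p$ groups, by results going back to Harris~\cite{Ha79}; see
\cite{BLLS14}.  Jaikin-Zapirain and Shusterman~\cite{JaSh19} proved it
for torsion-free Demushkin groups, on the way to the Hanna Neumann
inequality for those groups.  Jaikin-Zapirain and Souza~\cite{JaSo}
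proved it for finitely generated torsion-free pro-$p$ groups that are
virtually free-by-$\Z_p$.  Irrational values of invariants of this
kind are known from \cite{Au13,GrSc17,Pa13}, but those constructions
use groups with torsion.  The recently announced torsion-free abstract
group whose group algebra over $\F_2$ is not directly
finite~\cite{Op26} cannot be residually finite, so it embeds in no
pro-$p$ group.

Several related questions are not settled here.  We do not know
whether \eqref{equ:star} can fail for a torsion-free group that is
finitely presented, or whether our algebra $\F_p[[G]]$ has zero
divisors.  The analogue of \eqref{equ:star} for $\Z_p$-ranks is also
left open.  The rest of this introduction explains how the theorem
bears on generating numbers of open subgroups and outlines its proof.

\smallskip

Iwasawa asked for a description of the class $\mathscr{E}_n$ of
finitely generated pro-$p$ groups $E$ whose open subgroups $H$ obey
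the index formula
$$
d(H) = n + (d(E)-n) \, \lvert E:H \rvert.
$$
Free pro-$p$ groups form the class $\mathscr{E}_1$, and the
one-relator groups in $\mathscr{E}_2$ are the Demushkin
groups~\cite{DuLa83}.  Klopsch and Snopce~\cite{KlSn11} classified the
groups for which the slope $d(E)-n$ is zero.

An exact formula is exceptional, but an asymptotic one always holds.
Let $E$ be a finitely generated pro-$p$ group and let $\rho \colon E
\to G$ be an epimorphism onto an infinite group.  As $U$ shrinks to
$1$ through the open normal subgroups of $G$, the subgroups $H =
\rho^{-1}(U)$ satisfy
$$
d(H) = (\gamma + o(1)) \, \lvert E:H \rvert
$$
for some real number $\gamma$, the \emph{slope} of $\rho$.  This
follows from the Schreier inequality.  For $E \in \mathscr{E}_n$ the
slope is the integer $d(E)-n$.  For arbitrary finitely presented $E$,
Fox calculus shows that the slope is an integer whenever $G$ satisfies
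\eqref{equ:star}; for $G = \Z_p$ this is familiar from Iwasawa theory.
The conjecture thus says that the integrality of the slope in
Iwasawa's formula persists in all towers with torsion-free quotient
group.  It fails already for one-relator groups.

\begin{cor}\label{cor:slope}
  Let $G$ be the torsion-free group of Theorem~\ref{thm:main}.  Every
  real number $\gamma \in [1,2]$ is the slope of an epimorphism $E \to
  G$, where $E$ is a pro-$p$ group given by three generators and one
  relation.
\end{cor}

We do not know whether the slope of the identity map of a finitely
generated torsion-free pro-$p$ group is always an integer.

\smallskip

Here is the plan of the proof.  Over a finite $p$-group $P$,
non-integral values of $\beta_P$ abound, and they survive in every
split extension of $P$.  To remove torsion, however, one must pass to
extensions in which no element of order $p$ lifts to an element of
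order $p$.  Our main observation is that such an extension can be
\emph{almost} split, in a module-theoretic sense and with arbitrarily
small error; see Proposition~\ref{pro:split}.  We first treat $P =
C_p$, using the unit group of a truncated skew polynomial ring over a
large finite field.  The key estimate comes from the fact that a carry
in base $p$ cannot pass a run of empty digits.  Galois descent and
tensor induction then give the general case.  The inverse limit of a
tower of such extensions is torsion-free, while the errors can be made
summable.

Some ingredients are borrowed.  For $p=2$ the unit groups above are
close relatives of the Suzuki $2$-groups~\cite{Hi63}.  The element $x$
in Lemma~\ref{lem:carry} is an approximate version of the cyclic
shifted subgroups in Carlson's theory of rank varieties~\cite{Ca83}.
The analysis of $p$-adic digits is in the spirit of Quillen's weight
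argument in~\cite{Qu72}.  Tensor induction is used as in the Evens
norm~\cite{Ev91}.  The final reduction to two generators is an
application of a theorem of Chatzidakis~\cite{Ch94}.

\bigskip

\noindent \textit{Notation.}  Modules are left modules.  Dimensions
and tensor products are taken over $\F_p$ unless another field is
indicated.  For pro-$p$ groups, subgroups are closed and generation is
topological, and $d(H)$ is the least number of generators of $H$.  We
write $C_n$ for a cyclic group of order $n$.  Where confusion is
possible, $[g]$ is the group element $g$ viewed in a group algebra.


\section{Almost split extensions and preliminaries}

For a finite $p$-group $P$ and $a \in \F_p P$ put
$$
\beta_P(a) := \frac{\dim (\F_p P / \F_p P a)}{\lvert P \rvert}.
$$
Let $\tilde P \to P$ be an epimorphism of finite $p$-groups with
kernel $K$.  By Nakayama's lemma, a finite $\F_p \tilde P$-module $M$
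is generated over $\F_p K$ by $\dim M_K$ elements, so that $\dim M
\leq \lvert K \rvert \dim M_K$.  In particular,
\begin{equation}\label{equ:monotone}
  \beta_{\tilde P}(\tilde a) \leq \beta_P(a) \quad
  \text{whenever $\tilde a \in \F_p \tilde P$ maps to $a$.}
\end{equation}
For the same reason, the infimum defining $\beta_G(M)$ is a limit, and
it may be computed along any base of open normal subgroups of $G$.

Let $0 \leq \eps < 1$.  We call the epimorphism $\tilde P \to P$
\emph{$\eps$-split} if there is an $\F_p \tilde P$-module $W$ such
that
$$
\text{$W$ is cyclic as an $\F_p K$-module} \quad \text{and} \quad
\dim W \geq (1-\eps) \lvert K \rvert.
$$
A split epimorphism is $0$-split: take the permutation module on the
cosets of a complement.

\begin{pro}\label{pro:split}
  Let $P$ be a finite $p$-group and let $0 < \eps < 1$.  Then there is
  an $\eps$-split epimorphism of finite $p$-groups $\tilde P \to P$
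  whose kernel contains every element of order $p$ of $\tilde P$.
\end{pro}

The proof rests on a computation in the following groups.  Let $\ell
\geq 3$ be a power of $p$, and put
$$
m := p\ell, \qquad q := p^m, \qquad F := \F_q.
$$
Let $\sigma$ be the automorphism $c \mapsto c^{p^\ell}$ of $F$.  Form
the ring $F[\pi;\sigma]/(\pi^{p+1})$, in which $\pi c = \sigma(c) \pi$
for $c \in F$.  Its units of the form
$$
y = 1 + y_1 \pi + \dots + y_p \pi^p, \qquad y_1, \ldots, y_p \in F,
$$
make up a group $Q$ of order $q^p$.  The map $y \mapsto y_1$ is a
homomorphism from $Q$ onto the additive group of $F$.  Since the
characteristic is $p$,
$$
y^p = 1 + (y-1)^p = 1 + y_1 \sigma(y_1) \cdots \sigma^{p-1}(y_1)
\pi^p.
$$
Therefore
\begin{equation}\label{equ:order}
  y^p = 1 \quad \text{if and only if} \quad y_1 = 0.
\end{equation}
We shall repeatedly use that, for $j \in \Z$,
\begin{equation}\label{equ:power_sum}
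  \sum_{c \in F^*} c^j =
  \begin{cases}
    -1 & \text{if $j \equiv 0 \pmod{q-1}$,} \\
    0 & \text{otherwise.}
  \end{cases}
\end{equation}

\begin{lem}\label{lem:carry}
  The element $x := \sum_{c \in F^*} c^{-1} [1 + c\pi]$ of $FQ$
  satisfies
  $$
  \dim_F (FQ / FQx) \geq (1-\delta_\ell) \frac{\lvert Q \rvert}{p},
  \qquad \text{where} \quad
  \delta_\ell := \bigl( 1 - p^{-3p^2} \bigr)^{\lfloor \ell/3 \rfloor}.
  $$
\end{lem}

\begin{proof}
  Identify the dual of $FQ$ with the space of functions $f \colon Q
  \to F$.  The transpose of right multiplication by $x$ is the
  operator $D$ given by
  $$
  (Df)(y) = \sum_{c \in F^*} c^{-1} f(y(1+c\pi)).
  $$
  Hence $\dim_F (FQ/FQx) = \dim_F \ker D \geq \frac{1}{p} \dim_F \ker
  D^p$, and it suffices to prove that $\dim_F \ker D^p \geq
  (1-\delta_\ell) \lvert Q \rvert$.

  For $c \in F$, the power $c^{p^e}$ depends only on $e$ modulo $m$.
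  The monomials of degree at most $q-1$ in each of $y_1, \ldots, y_p$
  form a basis of the space of functions on $Q$.  Expanding their
  exponents in base $p$, we write them as
  \begin{equation}\label{equ:monomial}
    f(y) = \prod_{n=1}^p \prod_{e \in \Z/m\Z}
    \bigl( y_n^{p^e} \bigr)^{b_{n,e}}, \qquad 0 \leq b_{n,e} \leq p-1.
  \end{equation}
  For an integer $j$, let $B_j$ be the sum of all the digits $b_{n,e}$
  with $e \equiv j \pmod \ell$.  There are $p^2$ such digits, so $B_j
  < p^3$.  We say that $f$ \emph{has a gap} if
  \begin{equation}\label{equ:gap}
    B_{3s} = B_{3s+1} = B_{3s+2} = 0
  \end{equation}
  for some $s$ with $0 \leq s < \lfloor \ell/3 \rfloor$.  For each $s$
  this condition asks that $3p^2$ digits vanish, and different values
  of $s$ involve disjoint sets of digits.  The proportion of basis
  elements without a gap is therefore exactly $\delta_\ell$.  It
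  remains to prove that $D^p f = 0$ whenever $f$ has a gap.

  Fix such an $f$, an index $s$ as in \eqref{equ:gap} and an element
  $y \in Q$.  We have
  \begin{equation}\label{equ:Dp}
    (D^p f)(y) = \sum_{c_1, \ldots, c_p \in F^*}
    (c_1 \cdots c_p)^{-1} f(yz),
  \end{equation}
  where $z = (1+c_1\pi) \cdots (1+c_p\pi)$.  The coordinates of $z$
  are
  \begin{equation}\label{equ:z}
    z_r = \sum_{i_1 < \dots < i_r}
    c_{i_1} \sigma(c_{i_2}) \cdots \sigma^{r-1}(c_{i_r}),
    \qquad 1 \leq r \leq p.
  \end{equation}
  With the convention $y_0 = z_0 = 1$, those of $yz$ satisfy
  $$
  \bigl( (yz)_n \bigr)^{p^e} = \sum_{r=0}^n y_{n-r}^{p^e} \,
  z_r^{p^{e+(n-r)\ell}}.
  $$
  Substitute this into \eqref{equ:monomial} and multiply out.  Then
  $f(yz)$ becomes a linear combination of products $\Pi$ of factors
  $z_r^{p^e}$, where $1 \leq r \leq p$ and $e \in \Z/m\Z$, with
  coefficients that depend only on $y$.  Each $\Pi$ has at most $B_j$
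  factors with $e \equiv j \pmod \ell$.  We show that every $\Pi$
  contributes $0$ to \eqref{equ:Dp}.

  \smallskip

  \noindent \textit{Case 1:} $\Pi$ involves only $z_1$.  Then $\Pi =
  \varphi(c_1 + \dots + c_p)$ for a function $\varphi \colon F \to F$.
  Extend $\varphi$ linearly to the group algebra of the additive group
  of $F$.  The contribution of $\Pi$ is a multiple of the value of
  $\varphi$ at
  $$
  \Bigl( \sum_{c \in F^*} c^{-1} [c] \Bigr)^p = \sum_{c \in F^*}
  c^{-p} [pc] = \Bigl( \sum_{c \in F^*} c^{-1} \Bigr)^p [0] = 0.
  $$

  \noindent \textit{Case 2:} $\Pi$ has a factor $z_r^{p^{e_0}}$ with
  $r \geq 2$.  By \eqref{equ:z}, we can expand $\Pi$ as a sum of
  monomials
  \begin{equation}\label{equ:c_monomial}
    \prod_{i=1}^p \prod_{e \in \Z/m\Z}
    \bigl( c_i^{p^e} \bigr)^{k_{i,e}}.
  \end{equation}
  A factor of $\Pi$ with exponent $p^{e'}$ adds at most $1$ to
  $k_{i,e}$, and it adds nothing unless $e \equiv e' \pmod \ell$.
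  Thus $0 \leq k_{i,e} \leq B_e$.  The factor $z_r^{p^{e_0}}$ ensures
  that, in each monomial, there are indices $i$ and $i'$ with
  \begin{equation}\label{equ:far}
    k_{i,e_0} \neq 0 \quad \text{and} \quad k_{i',e_0+\ell} \neq 0.
  \end{equation}

  Suppose that the monomial \eqref{equ:c_monomial} makes a non-zero
  contribution to \eqref{equ:Dp}.  By \eqref{equ:power_sum},
  \begin{equation}\label{equ:congruence}
    \sum_{e \in \Z/m\Z} k_{i,e} \, p^e \equiv 1 \pmod{q-1}
    \qquad \text{for $1 \leq i \leq p$.}
  \end{equation}
  Put $u := \ell - 3s - 3$, so that $0 \leq u < \ell$.  Represent
  $\Z/m\Z$ by the integers $e$ with $-u \leq e < m-u$.  The three
  largest representatives are congruent to $3s$, $3s+1$, $3s+2$ modulo
  $\ell$, so $k_{i,e}$ vanishes there by \eqref{equ:gap}.  Hence the
  integers $N_i := \sum_e k_{i,e} \, p^{e+u}$ satisfy
  $$
  0 \leq N_i \leq (p^3-1)(1 + p + \dots + p^{m-4}) \leq
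  (p^3-1)(p^{m-3}-1) < q-1.
  $$
  By \eqref{equ:congruence} we have $N_i \equiv p^u \pmod{q-1}$, and
  $p^u < q-1$.  It follows that $N_i = p^u$, and hence that $k_{i,e} =
  0$ for $e > 0$.  So all non-zero $k_{i,e}$ have $-u \leq e \leq 0$.
  As $u < \ell \leq m - \ell$, no two such positions differ by $\ell$
  modulo $m$.  This contradicts \eqref{equ:far}.
\end{proof}

The module $FQ/FQx$ is defined over the large field $F$.  Adjoining a
Galois group to $Q$ brings it down to $\F_p$.

\begin{cor}\label{cor:cyclic}
  For every $\delta$ with $0 < \delta < 1$ there are a finite
  $p$-group $S$ and a $\delta$-split epimorphism $\chi \colon S \to
  C_p$ whose kernel contains every element of order $p$ of $S$.
\end{cor}

\begin{proof}
  Choose $\ell$ so large that $\delta_\ell \leq \delta$.  Let $L$ be
  the extension of $F$ of degree $p$.  The group $\Gamma :=
  \Gal(L/\F_p)$ is cyclic of order $pm$, which is a power of $p$.  It
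  acts on $Q$ through the coefficients $y_1, \ldots, y_p$.  Identify
  $C_p$ with the additive group of $\F_p$, and define
  $$
  S := Q \rtimes \Gamma, \qquad \chi(y\tau) := \Tr_{F/\F_p}(y_1) \quad
  (y \in Q, \ \tau \in \Gamma).
  $$
  Then $\chi$ is an epimorphism.  Its kernel is $T := Q_0 \rtimes
  \Gamma$, where $Q_0$ has index $p$ in $Q$.

  Suppose that $(y\tau)^p = 1$.  Then $\tau^p = 1$, so $\tau$ lies in
  $\Gal(L/F)$ and centralises $Q$.  Thus $y^p = 1$, and
  \eqref{equ:order} gives $y\tau \in T$.

  Each $\tau \in \Gamma$ defines a ring automorphism $\sum_y \lambda_y
  [y] \mapsto \sum_y \tau(\lambda_y) [\tau(y)]$ of $LQ$, and this
  automorphism fixes $x$.  Together with left multiplication by $Q$,
  these automorphisms make $W := LQ/LQx$ an $\F_p S$-module.  By
  Lemma~\ref{lem:carry},
  $$
  \dim_{\F_p} W = \lvert \Gamma \rvert \dim_L W \geq (1-\delta) \lvert
  \Gamma \rvert \lvert Q_0 \rvert = (1-\delta) \lvert T \rvert.
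  $$

  It remains to see that $W$ is cyclic over $\F_p T$.  Let $\bar x$ be
  the image of $x$ in $L[Q/Q_0] = LC_p$, and let $I$ be the
  augmentation ideal of this algebra.  By \eqref{equ:power_sum} we
  have $\bar x \in I$.  Under the isomorphism $I/I^2 \cong L$ that
  sends $[j] - [0]$ to $j \in \F_p$, the class of $\bar x$ corresponds
  to
  $$
  \sum_{c \in F^*} c^{-1} \Tr_{F/\F_p}(c) = \sum_{i=0}^{m-1} \sum_{c
    \in F^*} c^{p^i-1} = -1.
  $$
  Hence $\bar x$ generates $I$, and the augmentation induces a
  $\Gamma$-equivariant isomorphism $W_{Q_0} \cong L$.  By the normal
  basis theorem $L \cong \F_p \Gamma$ as an $\F_p \Gamma$-module, so
  $\dim W_T = 1$.  Nakayama's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:split}]
  We may assume that $P \neq 1$.  Let $X$ be the disjoint union of the
  coset spaces $P/C$, where $C$ runs over the subgroups of order $p$
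  of $P$.  Identify each $C$ with $C_p$ and choose coset
  representatives $t_\xi$ for $\xi \in X$.  For $h \in P$ and $\xi \in
  P/C$ write $h t_\xi = t_{h\xi} \, \kappa(h,\xi)$ with $\kappa(h,\xi)
  \in C$.  This defines the monomial representation
  $$
  \mu \colon P \to C_p \wr \Sym(X),
  $$
  in which $\mu(h)$ induces the permutation $\xi \mapsto h\xi$ and has
  coordinates $\kappa(h,\xi)$.  If $h$ has order $p$, then $\mu(h)$
  fixes the trivial coset in $P/\langle h \rangle$, and its coordinate
  at that point is non-trivial.

  Choose $\delta > 0$ with $(1-\delta)^{\lvert X \rvert} \geq 1-\eps$.
  Take $\chi \colon S \to C_p$ from Corollary~\ref{cor:cyclic}, with
  kernel $T$ and module $W$.  Write $\chi_* \colon S \wr \Sym(X) \to
  C_p \wr \Sym(X)$ for the induced epimorphism, and put
  $$
  \tilde P := \{ (h,g) \in P \times (S \wr \Sym(X)) \mid \mu(h) =
  \chi_*(g) \}.
  $$
  The projection $\tilde P \to P$ is onto and has kernel $K = T^X$.
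  In particular, $\tilde P$ is a finite $p$-group.

  Suppose that $(h,g) \in \tilde P$ has order $p$ and that $h \neq 1$.
  Then $g$ fixes a point $\xi \in X$ at which its coordinate $g_\xi$
  satisfies $\chi(g_\xi) \neq 1$.  On the stabiliser of $\xi$, taking
  the coordinate at $\xi$ is a homomorphism to $S$.  Hence $g_\xi^p =
  1$, contrary to the choice of $\chi$.  So all elements of order $p$
  lie in $K$.

  Finally, $S \wr \Sym(X)$ acts on the tensor power $W^{\otimes X}$,
  with $\Sym(X)$ permuting the factors.  This makes $W^{\otimes X}$ an
  $\F_p \tilde P$-module.  As an $\F_p K$-module it is a quotient of
  $(\F_p T)^{\otimes X} = \F_p K$.  Its dimension is at least
  $(1-\delta)^{\lvert X \rvert} \lvert K \rvert \geq (1-\eps) \lvert K
  \rvert$.
\end{proof}

\begin{rem*}
  For $P \neq 1$ the proposition is false with $\eps = 0$.  The module
  in the definition would be free over $K$, and hence over every
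  elementary abelian subgroup of $\tilde P$.  By Chouinard's
  theorem~\cite{Ch76} it would be free over $\tilde P$, although its
  dimension is only $\lvert K \rvert$.
\end{rem*}

Two further lemmas let us control $\beta$ along a tower.  The first
says that little is lost in an almost split extension.

\begin{lem}\label{lem:lift}
  Let $\tilde P \to P$ be an $\eps$-split epimorphism of finite
  $p$-groups.  Then every $a \in \F_p P$ has a preimage $\tilde a \in
  \F_p \tilde P$ with
  $$
  (1-\eps) \beta_P(a) \leq \beta_{\tilde P}(\tilde a) \leq \beta_P(a).
  $$
\end{lem}

\begin{proof}
  Let $K$ and $W$ be as in the definition.  The space $W_K$ is
  $1$-dimensional, so the $p$-group $\tilde P$ acts trivially on it.
  Let $\lambda \colon W \to W_K \cong \F_p$ be the projection, and
  choose $w \in W$ with $\lambda(w) = 1$.

  Let $\tilde P$ act diagonally on $V := \F_p P \otimes W$.  The
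  module homomorphism $\id \otimes \lambda \colon V \to \F_p P$
  identifies $V_K$ with $\F_p P$, and it sends $v := 1 \otimes w$ to
  $1$.  By Nakayama's lemma, $v$ generates $V$.  We can therefore find
  $\tilde a \in \F_p \tilde P$ with $\tilde a v = a \otimes w$.
  Applying $\id \otimes \lambda$ shows that $\tilde a$ maps to $a$.

  The quotient $(\F_p P / \F_p P a) \otimes W$ of $V$ is generated by
  the image of $v$, which $\tilde a$ annihilates.  It is thus a
  quotient of $\F_p \tilde P / \F_p \tilde P \tilde a$, and its
  dimension is at least $\beta_P(a) \lvert P \rvert \cdot (1-\eps)
  \lvert K \rvert$.  This gives the first inequality.  The second is
  \eqref{equ:monotone}.
\end{proof}

The second lemma lowers $\beta$ in small steps.

\begin{lem}\label{lem:steps}
  Let $P$ be a finite $p$-group, let $a$ lie in the augmentation ideal
  of $\F_p P$, and let $n$ be a power of $p$.  For every real number
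  $\eta$ with $0 \leq \eta \leq \beta_P(a)$ there is a preimage $b \in
  \F_p[P \times C_n]$ of $a$ with
  $$
  \eta \leq \beta_{P \times C_n}(b) \leq \eta + 1/n.
  $$
\end{lem}

\begin{proof}
  Write $\F_p C_n = \F_p[t]/(t^n)$, where $1+t$ generates $C_n$.  The
  elements $b_i := a + t^i$, for $1 \leq i \leq n$, are preimages of
  $a$.  Right multiplication by $a$ on $\F_p P$ is nilpotent; let
  $n_1, \ldots, n_r$ be the sizes of its Jordan blocks.  The cokernel
  of right multiplication by $b_i$ on $\F_p[P \times C_n]$ is the
  direct sum of the spaces
  $$
  \F_p[s,t]/(s^{n_j}, \, t^n, \, s+t^i) \cong \F_p[t]/(t^{i n_j}, \,
  t^n), \qquad 1 \leq j \leq r.
  $$
  Hence $\beta_{P \times C_n}(b_i) = \psi(i)$, where
  $$
  \psi(i) := \frac{1}{n \lvert P \rvert} \sum_{j=1}^r \min \{ i n_j, n
  \}.
  $$
  We have $\psi(0) = 0$ and $\psi(n) = r/\lvert P \rvert =
  \beta_P(a)$.  Since $\sum_j n_j = \lvert P \rvert$, we also have
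  $\psi(i) \leq \psi(i-1) + 1/n$.  Take $b := b_i$ for the least $i
  \geq 1$ with $\psi(i) \geq \eta$.
\end{proof}


\section{The construction -- proof of Theorem~\ref{thm:main}}

We first construct a countably based torsion-free group over which all
the required values occur.  We then embed it in a $2$-generator group
and deduce Corollary~\ref{cor:slope}.

\subsection{} Put $P_1 := 1$.  Given the finite $p$-group $P_j$, use
Proposition~\ref{pro:split} to choose a $2^{-j}$-split epimorphism of
finite $p$-groups
$$
P_{j+1} \to P_j \times C_{p^j}
$$
whose kernel contains every element of order $p$ of $P_{j+1}$.
Composing with the projections onto $P_j$, we obtain an inverse system
with surjective maps.  Let
$$
G_0 := \varprojlim P_j.
$$
This pro-$p$ group has only countably many open subgroups.  If $g \in
G_0$ satisfies $g^p = 1$, then its image in $P_{j+1}$ has order at
most $p$, so its image in $P_j$ is trivial.  As this holds for every
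$j$, we get $g = 1$.  Thus $G_0$ is torsion-free.

\subsection{} Let $\alpha \in [0,1]$.  We claim that there is $a \in
\F_p[[G_0]]$ with
\begin{equation}\label{equ:value}
  \beta_{G_0} \bigl( \F_p[[G_0]] / \F_p[[G_0]] a \bigr) = \alpha.
\end{equation}
For $\alpha = 1$ take $a = 0$.  Now suppose that $\alpha < 1$.  The
numbers
$$
\theta_j := \prod_{i \geq j} (1 - 2^{-i})
$$
are positive and increase to $1$, so we can fix $j_0$ with
$\theta_{j_0} \geq \alpha$.  We construct compatible elements $a_j \in
\F_p P_j$, all of augmentation $0$, such that
\begin{equation}\label{equ:invariant}
  \beta_{P_j}(a_j) \geq \alpha/\theta_j \qquad \text{for $j \geq j_0$.}
\end{equation}

Start with $a_j := 0$ for $j \leq j_0$, and suppose that $a_j$ has
been found for some $j \geq j_0$.  Lemma~\ref{lem:steps}, with $\eta =
\alpha/\theta_j$, provides a preimage $b_j \in \F_p[P_j \times
C_{p^j}]$ of $a_j$ with
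$$
\alpha/\theta_j \leq \beta_{P_j \times C_{p^j}}(b_j) \leq
\alpha/\theta_j + p^{-j}.
$$
Lift $b_j$ to $a_{j+1} \in \F_p P_{j+1}$ by Lemma~\ref{lem:lift}.
Since $\theta_j = (1-2^{-j}) \theta_{j+1}$, we obtain
\begin{equation}\label{equ:squeeze}
  \alpha/\theta_{j+1} \leq \beta_{P_{j+1}}(a_{j+1}) \leq
  \alpha/\theta_j + p^{-j}.
\end{equation}
This establishes \eqref{equ:invariant} for $j+1$.

The sequence $(a_j)$ defines an element $a$ of $\F_p[[G_0]] =
\varprojlim \F_p P_j$.  The left-hand side of \eqref{equ:value} is
$\lim_j \beta_{P_j}(a_j)$, and this limit equals $\alpha$ by
\eqref{equ:squeeze}.

\subsection{} Chatzidakis~\cite{Ch94} proved that every pro-$p$ group
with only countably many open subgroups embeds in a $2$-generator
pro-$p$ group in which each torsion element is conjugate to an element
of the given group.  Applied to $G_0$, this yields a torsion-free
$2$-generator pro-$p$ group $G$ that contains $G_0$ as a closed
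subgroup.

Let $a \in \F_p[[G_0]] \subseteq \F_p[[G]]$ satisfy \eqref{equ:value}.
For an open normal subgroup $U$ of $G$, let $a_U$ denote the image of
$a$ in $\F_p[G/U]$.  This algebra is a free right module of rank
$\lvert G : G_0 U \rvert$ over $\F_p[G_0U/U]$, which contains $a_U$.
Therefore
$$
\beta_{G/U}(a_U) = \beta_{G_0U/U}(a_U).
$$
The subgroups $G_0 \cap U$ form a base of open normal subgroups of
$G_0$.  Passing to the limit gives $\beta_G ( \F_p[[G]] / \F_p[[G]] a
) = \alpha$, and Theorem~\ref{thm:main} is proved. \qed

\subsection{} It remains to prove Corollary~\ref{cor:slope}.  Choose
$a \in \F_p[[G]]$ as in the theorem, for $\alpha = \gamma - 1$.  Let
$\mathcal{F}$ be the free pro-$p$ group on $x_1, x_2, x_3$.  Define an
epimorphism $\rho \colon \mathcal{F} \to G$ by sending $x_1, x_2$ to
generators of $G$ and $x_3$ to $1$.  Let $e_1, e_2, e_3$ be the
standard basis of $\F_p[[G]]^3$, and let
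$$
\partial \colon \mathcal{F} \to \F_p[[G]]^3
$$
be the continuous crossed homomorphism with $\partial x_i = e_i$.

On $\ker \rho$ the map $\partial$ is a homomorphism, and $\partial(f
x_3 f^{-1}) = \rho(f) e_3$ for $f \in \mathcal{F}$.  By compactness,
$\partial$ maps the closed normal subgroup generated by $x_3$ onto
$\F_p[[G]] e_3$.  Choose $w$ in this subgroup with $\partial w = a
e_3$.  Then $\rho$ factors through the pro-$p$ group
$$
E := \langle x_1, x_2, x_3 \mid w \rangle.
$$

Let $U$ be an open normal subgroup of $G$, with preimages $N$ in
$\mathcal{F}$ and $H$ in $E$.  The Frattini quotient $N/\Phi(N)$ has
dimension $2 \lvert G:U \rvert + 1$, by the Schreier formula.  By the
standard exact sequence of Fox calculus \cite[Chapter~V, \S 6]{NSW08},
$\partial$ embeds it in $\F_p[G/U]^3$ as a $G/U$-module.  The normal
subgroup generated by $w$ has image $\F_p[G/U] a_U e_3$.  Hence
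\begin{align*}
  d(H) & = 2 \lvert G:U \rvert + 1 - \dim \F_p[G/U] a_U \\
  & = 1 + \bigl( 1 + \beta_{G/U}(a_U) \bigr) \lvert E:H \rvert.
\end{align*}
As $U$ shrinks to $1$, the coefficient of $\lvert E:H \rvert$ tends to
$1 + \alpha = \gamma$. \qed

\end{document}
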